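\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Sph}{{\mathbf S}}
\newcommand{\Haus}{{\mathcal H}}
\newcommand{\p}{\partial}
\newcommand{\tr}{\mathop{\rm tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Quermassintegral inequalities for $k$-convex hypersurfaces
via transportation to a lower dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Alexandrov--Fenchel inequalities between the curvature
integrals of order at most $k$ hold, up to a constant depending only on the
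dimension, for every closed $k$-convex hypersurface immersed in $\R^{n+1}$.
For $k\ge 2$, earlier results required either $(k+1)$-convexity or a restriction
on the shape or topology of the hypersurface. Our constant is explicit. It is not
the conjectured sharp value $1$, but for fixed $k$ it tends to $1$ as
$n\to\infty$. The proof transports the hypersurface optimally to a ball of
dimension $n-k+1$. The resulting Monge--Amp\`ere equation contains an integral
over the fibres of the map. We arrange for this to be their total absolute
curvature, which is bounded below for topological reasons. The same argument
yields an isoperimetric inequality for $k$-convex hypersurfaces with boundary.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed hypersurface in $\R^{n+1}$, with area measure $\mu$, and let
$\sigma_j$ be the $j$-th elementary symmetric function of its principal
curvatures. Normalize the curvature integrals, or quermassintegrals,
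\begin{equation}\label{Mj}
M_j := \frac{1}{\binom nj |\Sph^n|}\int_\Sigma \sigma_j \,d\mu ,
\end{equation}
so that a sphere of radius $R$ has $M_j=R^{n-j}$. When $\Sigma$ is convex, the
classical inequalities of Alexandrov and Fenchel \cite{Schneider} assert
\begin{equation}\label{AF}
M_l^{1/(n-l)} \le C\, M_k^{1/(n-k)}, \qquad 0\le l<k\le n-1,
\end{equation}
with $C=1$. It has long been conjectured that convexity can be relaxed to
{\em $k$-convexity}, meaning $\sigma_1,\ldots,\sigma_k\ge 0$. Trudinger
\cite{Trudinger} proposed a proof by Hessian equations. Guan and Li \cite{GuanLi}
observed that it is incomplete, and established the conjecture for star-shaped
hypersurfaces. It is also known for $k=1$ when $\Sigma$ is outward minimizing,
by an argument of Huisken (see \cite{GuanLi} \cite{AFM}). Recent work covers
spiral-star-shaped \cite{Li} and certain axisymmetric \cite{ShengWang}
hypersurfaces, all surfaces in $\R^3$ \cite{LiLi1} \cite{FogagnoloMazzieri},
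and the case $(l,k)=(n-2,n-1)$ when $\Sigma$ is diffeomorphic to a sphere \cite{LiLi2}.

Without such restrictions, even the existence of a finite constant $C=C(n)$ in
\eqref{AF} is a problem. For $k=1$ it follows from the inequality of Michael and
Simon \cite{MichaelSimon} and Allard \cite{Allard}. For $k\ge 2$, Chang and Wang
\cite{ChangWang} used optimal transportation to obtain such a constant, but only
for $(k+1)$-convex hypersurfaces. The same extra hypothesis appears in Wang's
localized inequalities \cite{Wang}, and in the sharp comparisons with enclosed
volume of \cite{ChangWang2} \cite{Qiu}. To our knowledge, it has remained open for
every $2\le k\le n-1$ whether \eqref{AF} holds for all $k$-convex hypersurfaces
with any constant at all; see the recent accounts in \cite{ShengWang} \cite{LiLi2}.

This article answers that question affirmatively. Set $d:=n-k+1$. Our main result,
Theorem \ref{T:main} of \S\ref{S:main}, states that every closed $k$-convex
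immersed hypersurface satisfies
\begin{equation}\label{main}
M_{k-1}^{(d-1)/d}\le L(n,k)\,M_k,
\qquad L(n,k):=\min\{k,\,e^{k^6/d}\}\,(n+1)^{3k/d}.
\end{equation}
Iterating gives \eqref{AF} for all $l<k$; see Corollary \ref{C:all}. Letting
$\Sigma$ be a sphere shows that $L(n,k)$ cannot be replaced by a number less than $1$.
For fixed $k$ we have $L(n,k)=1+O(n^{-1}\log n)$, so \eqref{main} is
asymptotically sharp. This is the rate which Brendle's form of the
Michael--Simon inequality \cite{Brendle} yields for $k=1$. We do not prove
\eqref{AF} with $C=1$.

Our setting is as follows. Fix $1\le k\le n-1$, and abbreviate $r:=k-1$, so
that $d+r=n$. Let $x:\Sigma\longrightarrow\R^{n+1}$ be a smooth immersion of a
compact $n$-manifold, without boundary until \S\ref{S:boundary}, equipped with a
unit normal field $\nu$. Its shape operator is $A=d\nu$, so that $A=I$ on the unit
sphere with outer normal. The eigenvalues of $A$ form the vector
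$\kappa=(\kappa_1,\ldots,\kappa_n)$. We write $\sigma_{j;i}$ for $\sigma_j$
evaluated on $\kappa$ with its $i$-th entry deleted. The {\em Newton tensor}
$T$ has the same eigenvectors as $A$, with eigenvalues $\sigma_{r;i}$. We regard it as
a symmetric endomorphism of $\R^{n+1}$ by setting $T\nu=0$. It is divergence
free on $\Sigma$ and satisfies $\tr(TA)=k\sigma_k$ \cite{Reilly}. The
Hessian of $U\circ x$ on $\Sigma$ is the restriction of $D^2U$ minus
$(DU\cdot\nu)A$, so
\begin{equation}\label{Reilly}
\int_\Sigma \tr (T\,D^2U)\,d\mu = k\int_\Sigma \sigma_k\, DU\cdot\nu\,d\mu
\end{equation}
for each smooth function $U$ on $\R^{n+1}$. When $\Sigma$ is $k$-convex,
$T\ge0$. Thus \eqref{Reilly} bounds $M_k$ from below whenever we can produce a
convex function $U$ with bounded gradient whose Hessian is large along $\Sigma$.

To construct $U$ we use the idea of McCann and Pass \cite{McCannPass}. They showed
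that when a density on a space of dimension $n$ is transported optimally to a
density on a space of dimension $d<n$, the potential $v$ on the smaller space
solves a Monge--Amp\`ere equation in which the Jacobian is integrated over the
$(n-d)$-dimensional fibres of the optimal map. Let $P$ be the orthogonal projection
onto a $d$-dimensional subspace $E\subset\R^{n+1}$, and let $J$ be the Jacobian of
$\pi:=P\circ x$. Transport a probability density $\rho$ on $\Sigma$ to the
uniform density on the unit ball of $E$, whose volume we call $\omega_d$, with surplus
$s(y,w)=\pi(y)\cdot w$. Their equation then reads
\begin{equation}\label{MP}
\frac1{\omega_d}=\det D^2v(w)\int_{\pi^{-1}(Dv(w))}\frac{\rho}{J}\,d\Haus^{r}.
\end{equation}
Here almost every non-empty fibre is a {\em closed} hypersurface of a
$k$-dimensional affine space. We choose $\rho$ so that the integral in \eqref{MP}
is proportional to the total absolute curvature of the fibre. This is at least
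$|\Sph^r|$, whatever the size and shape of the fibre. The Legendre transform $u$ of $v$
therefore has its Hessian determinant bounded below on $\pi(\Sigma)$, and we take
$U=u\circ P$; see Theorem \ref{T:potential} of \S\ref{S:MA}.

The choice $d=n-k+1$ is dictated by the algebra of \S\ref{S:algebra}. On a
$k$-convex hypersurface, the $r\times r$ minors of $A$, which give the curvature
of the fibres, are bounded above by a multiple of $\sigma_{r}$. At the same time $d$ of
the eigenvalues of $T$ are bounded below by a multiple of $\sigma_r$. Neither
fact requires a sign on $\sigma_{k+1}$. Averaging over $E$ in \S\ref{S:main}
completes the proof, and \S\ref{S:boundary} extends it to hypersurfaces with boundary.

Several ingredients have precedents. Projecting a submanifold, transporting the
projected measure to a ball, and averaging over subspaces is the scheme of
Castillon \cite{Castillon} and of Chang and Wang \cite{ChangWang}. They project
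onto subspaces of the same dimension as $\Sigma$, so their fibres are generically finite sets.
Serre \cite{Serre} tested non-negative tensors of controlled divergence against
Brenier maps to estimate their determinants, as we do in Corollary \ref{C:fixedE}.
Transportation between unequal dimensions in the opposite direction, with the
submanifold as the smaller space, underlies the Michael--Simon inequalities of
\cite{BrendleEichmair} \cite{HanXu}.

\section{A Monge--Amp\`ere equation with closed fibres}
\label{S:MA}

Throughout this section the subspace $E$ is fixed, and $F:=E^\perp$ has dimension
$k$. Since $d\pi\,d\pi^{T}=I_E-P\nu\otimes P\nu$, the Jacobian of $\pi$ is
$J=|\nu-P\nu|$. At a point $y$ where $J>0$, the space $V:=T_y\Sigma\cap F$ has
dimension $r$. Let $A|_V$ be the restriction of the second fundamental
form to $V$, with $\det A|_V:=1$ if $r=0$, and define
\begin{equation}\label{source}
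K:=\frac{|\det A|_V|}{J^{r}},\qquad
Z_E:=\int_{\{J>0\}} JK\,d\mu .
\end{equation}
Our source density is $\rho:=JK/Z_E$ on $\{J>0\}$, extended by zero.

The non-degeneracy hypothesis of \cite{McCannPass} fails where $J=0$, so we derive
the form of \eqref{MP} that we need from the following theorem of Brenier
\cite{Brenier} and McCann \cite[Theorem 4.4]{McCann}. If $h$ is a compactly
supported probability density on $\R^d$, there is a convex $1$-Lipschitz function
$u:\R^d\longrightarrow\R$ whose gradient pushes $h$ forward to the uniform density on
the unit ball, and whose Alexandrov Hessian satisfies
\begin{equation}\label{BM}
\det D^2u=\omega_d\,h \qquad \mbox{a.e.\ on } \{h>0\}.
\end{equation}

\begin{theorem}[Closed fibres bound the Jacobian below]\label{T:potential}
Let $\Sigma$ be closed and suppose $Z_E<\infty$. Then $Z_E>0$, and there is a convex
$1$-Lipschitz function $u:E\longrightarrow\R$ such that $Du\circ\pi$ pushes
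$\rho\,d\mu$ forward to the uniform measure on the unit ball of $E$, and
\begin{equation}\label{Jacobian}
\det D^2u(z)=\frac{\omega_d}{Z_E}\int_{\pi^{-1}(z)}K\,d\Haus^r
\ \ge\ \frac{\omega_d|\Sph^r|}{Z_E}
\qquad\mbox{for a.e. } z\in\pi(\Sigma).
\end{equation}
\end{theorem}

\begin{proof}
By the co-area formula, $\pi$ pushes the measure $JK\,d\mu$ on $\{J>0\}$ forward to
the density
$$
g(z):=\int_{\pi^{-1}(z)\cap\{J>0\}}K\,d\Haus^r
$$
on $E$. By Sard's theorem, almost every $z\in\pi(\Sigma)$ is a regular value of
$\pi$. For such $z$, the fibre $\pi^{-1}(z)$ is a non-empty closed $r$-manifold,
immersed in $z+F$ with tangent space $V$ and unit normal $\nu_F:=(\nu-P\nu)/J$.
A vector $Y\in V$ is orthogonal both to $E$ and to $\nu_F$. Hence
$D_X\nu_F\cdot Y=D_X\nu\cdot Y/J$ for $X,Y\in V$, and $K$ is the Jacobian of the
Gauss map $\nu_F$ of the fibre.

We claim $g(z)\ge|\Sph^r|$. For $r\ge1$ this is the inequality of Chern and Lashof
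\cite{ChernLashof}. Indeed, for each unit vector $e\in F$ the height function
$x\cdot e$ has at least two critical points on the fibre, and $\nu_F=\pm e$ at each
of them. Integrating over $e$ and using the area formula gives
$2g(z)\ge2|\Sph^r|$. For $r=0$, $g(z)$ is the number of points in the fibre. This is
positive, and it is even because $\pi$ is not surjective and so has degree zero
mod $2$. Thus $g(z)\ge2=|\Sph^0|$.

Fix a unit vector $e\in F$. Where $x\cdot e$ attains its maximum on $\Sigma$ we have
$J=1$, so $\pi(\Sigma)$ has non-empty interior. It follows that $Z_E=\int_Eg>0$.
Now apply \eqref{BM} with $h=g/Z_E$.
\end{proof}

When $T\ge0$, the form $PTP$ is non-negative on $E$, and we set
$$
b_E:=\big(\det\nolimits_E PTP\big)^{1/d}.
$$

\begin{corollary}[One curvature inequality for each subspace]\label{C:fixedE}
If $\Sigma$ is closed and $k$-convex and $Z_E<\infty$, then
\begin{equation}\label{fixedE}
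d\int_\Sigma b_E\,d\mu\le k\Big(\frac{Z_E}{\omega_d|\Sph^r|}\Big)^{1/d}
\int_\Sigma\sigma_k\,d\mu .
\end{equation}
\end{corollary}

\begin{proof}
Let $u_\epsilon$ be a standard mollification of the function $u$ from Theorem
\ref{T:potential}. It is smooth and convex, with $|Du_\epsilon|\le1$. Insert
$U=u_\epsilon\circ P$ in \eqref{Reilly}. Since $\sigma_k\ge0$ and $T\ge 0$, the
arithmetic-geometric mean inequality gives
\begin{equation}\label{AMGM}
k\int_\Sigma\sigma_k\,d\mu
\ge\int_\Sigma\tr\big(PTP\,(D^2u_\epsilon\circ\pi)\big)\,d\mu
\ge d\int_\Sigma b_E\,(\det D^2u_\epsilon\circ\pi)^{1/d}\,d\mu .
\end{equation}
The Alexandrov Hessian is the density of the absolutely continuous part of the
distributional Hessian, so $D^2u_\epsilon\to D^2u$ almost everywhere on $E$.

If $J=0$ at some point, then $\nu\in E$ is a null vector of $PTP$ there, so
$b_E=0$. By the co-area formula, the preimage under $\pi$ of a Lebesgue null set meets
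$\{J>0\}$ in a $\mu$-null set. Consequently, both the convergence above and the bound
\eqref{Jacobian} hold at $z=\pi(y)$ for $\mu$-a.e.\ $y$ with $b_E(y)>0$. Fatou's lemma
applied to \eqref{AMGM} now yields \eqref{fixedE}.
\end{proof}

\section{Concerning the spectrum of the Newton tensor}
\label{S:algebra}

To exploit \eqref{fixedE} we must bound $K$ above and $b_E$ below in terms of
$\sigma_r$. This section supplies the necessary algebra. Bounds of this kind go back
to Lin and Trudinger \cite{LinTrudinger}. We give proofs because the dependence of
the constants on $n$ matters to us.

Let $\Gamma_k:=\{\kappa\in\R^n\mid\sigma_1,\ldots,\sigma_k>0\}$. The hypersurface is
$k$-convex precisely when $\kappa$ lies in the closure $\bar\Gamma_k$ at each point.
We use three standard facts, for which see \cite[\S2]{HuiskenSinestrari}.
\begin{enumerate}
\item[(F1)] Deleting an entry from $\kappa\in\Gamma_k$ leaves a vector in the cone
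$\Gamma_{k-1}$ of $\R^{n-1}$. In particular $T\ge0$ on $\bar\Gamma_k$.
\item[(F2)] (Newton) Every real vector satisfies
$\sigma_k\sigma_{k-2}\le\frac{k-1}{k}\sigma_{k-1}^2$ for $k\ge2$.
\item[(F3)] The cone $\Gamma_k$ is convex, and $\sigma_k/\sigma_{k-1}$ is concave on it.
\end{enumerate}
For $\kappa\in\Gamma_k$, denote the normalized eigenvalues of $T$ by
$t_i:=\sigma_{r;i}/\sigma_r>0$. They satisfy $\sum_it_i=d$ and, when $r\ge 1$,
\begin{equation}\label{expansion}
(1-t_i)\,\sigma_r=\kappa_i\,\sigma_{r-1;i}.
\end{equation}

\begin{lemma}[Upper bounds]\label{L:upper}
Let $1\le k\le n$ and $\kappa\in\Gamma_k$. Then $t_i\le k$ for each $i$, and
$|\kappa_{i_1}\cdots\kappa_{i_r}|\le r!\,\sigma_r$ for all distinct indices
$i_1,\ldots,i_r$.
\end{lemma}

\begin{proof}
Both claims are trivial for $k=1$. For $k\ge2$, apply (F2) to $\kappa$ with its
$i$-th entry deleted, and use \eqref{expansion}:
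$$
0<\sigma_k\sigma_{r-1;i}
=\sigma_{k;i}\sigma_{r-1;i}+\kappa_i\sigma_{r;i}\sigma_{r-1;i}
\le\sigma_{r;i}\,\sigma_r\Big(\frac{k-1}{k}t_i+1-t_i\Big).
$$
Hence $t_i\le k$. It follows that $|1-t_i|\le r$, so \eqref{expansion} gives
$|\kappa_i|\sigma_{r-1;i}\le r\sigma_r$. The second claim follows from this and (F1)
by induction on $k$.
\end{proof}

The next lemma shows that most of the $t_i$ are close to $1$ when $n$ is large.
It is needed only for the asymptotic sharpness of \eqref{main}.

\begin{lemma}[Dimension-free variance]\label{L:variance}
If $\kappa\in\Gamma_k$, then $\sum_{i=1}^n(1-t_i)^2\le kr^3$.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. The polynomial
$p(s):=\prod_i(1+s\kappa_i)=\sum_j\sigma_js^j$ has only real zeros, hence so does
its derivative of order $r-1$. Thus there are real numbers $\lambda_a$ such that
$$
\prod_a(1+s\lambda_a)=\frac{p^{(r-1)}(s)}{p^{(r-1)}(0)}
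=1+r\frac{\sigma_r}{\sigma_{r-1}}\,s
+\binom{r+1}{2}\frac{\sigma_{k}}{\sigma_{r-1}}\,s^2+\cdots .
$$
The coefficient of $s^2$ is positive, so
$\sum_a\lambda_a^2\le(\sum_a\lambda_a)^2=(r\sigma_r/\sigma_{r-1})^2$.

For each $c>0$, Rolle's theorem on the interval $[-1/c,1/c]$ shows
$$
\#\{i:|\kappa_i|\ge c\}\le\#\{a:|\lambda_a|\ge c\}+r-1 .
$$
Let $S$ consist of $r-1$ indices for which $|\kappa_i|$ is largest. Then
$\#\{i\notin S:|\kappa_i|\ge c\}\le\#\{a:|\lambda_a|\ge c\}$, and integrating
against $2c\,dc$ gives $\sum_{i\notin S}\kappa_i^2\le\sum_a\lambda_a^2$.

Lemma \ref{L:upper}, with $r$ in place of $k$, gives
$0<\sigma_{r-1;i}\le r\sigma_{r-1}$. By \eqref{expansion}, therefore,
$|1-t_i|\le r|\kappa_i|\sigma_{r-1}/\sigma_r$, whence
$\sum_{i\notin S}(1-t_i)^2\le r^4$. Each of the $r-1$ indices in $S$ contributes at most
$r^2$. The total is at most $r^4+r^3=kr^3$.
\end{proof}

\begin{proposition}[The Newton tensor has $d$ large eigenvalues]\label{P:lower}
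Let $\kappa\in\Gamma_k$, labelled so that $t_1\le\cdots\le t_n$, and set
$\theta:=\min\{k,e^{k^6/d}\}$. Then
\begin{equation}\label{product}
\prod_{j=k}^nt_j\ge\theta^{-d}\binom nr^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $j\ge k$. Let $\chi\in\Gamma_k$ have its first $j$ entries equal to $1$ and the
rest equal to $0$. The function $q=\sigma_k/\sigma_{r}$ is concave and homogeneous of
degree one, so $q(\chi)\le Dq(\kappa)\cdot\chi$. With the convention
$\sigma_{-1;i}=0$, this says
$$
\frac{j-r}{k}\le\sum_{i\le j}
\Big(t_i-\frac{\sigma_k\sigma_{r-1;i}}{\sigma_r^2}\Big)\le j\,t_j .
$$
Multiplying the bounds $t_j\ge(j-r)/(jk)$ for $k\le j\le n$ gives
\eqref{product} with $k$ in place of $\theta$.

The same bounds show $t_j\ge k^{-2}$ for $j\ge k$. For these indices,
$$
\log t_j\ge1-\frac1{t_j}=(t_j-1)-\frac{(t_j-1)^2}{t_j}\ge(t_j-1)-k^2(t_j-1)^2 .
$$
Since all $n$ of the $t_i$ have mean $d/n\le 1$, so that the $r$ smallest have mean at
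most $1$, we find $\sum_{j\ge k}(t_j-1)=-\sum_{j<k}t_j\ge-r$. Lemma
\ref{L:variance} now yields $\sum_{j\ge k}\log t_j\ge-r-k^3r^3\ge-k^6$. This proves
\eqref{product} with $e^{k^6/d}$ in place of $\theta$.
\end{proof}

After clearing denominators, Lemma \ref{L:upper} and Proposition \ref{P:lower}
extend by continuity to $\bar\Gamma_k$.

\begin{example}[The target dimension cannot be raised]
The cylinder $\Sph^r\times\R^d$ has $\sigma_r=1$, and its Newton tensor is the
orthogonal projection onto $\R^d$. Thus no lower bound in terms of $\sigma_r$ is
available for more than $d$ eigenvalues of $T$. For $k\ge2$, the determinant of $T$
vanishes on every subspace of dimension $n$.
\end{example}

\section{Quermassintegral inequalities from optimal transport}
\label{S:main}

We now combine the two preceding sections by averaging over the subspace $E$.

\begin{theorem}[Consecutive quermassintegrals]\label{T:main}
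Fix $1\le k\le n-1$ and $d=n-k+1$. Every closed $k$-convex hypersurface immersed in
$\R^{n+1}$ satisfies
$$
M_{k-1}^{(d-1)/d}\le\min\{k,\,e^{k^6/d}\}\,(n+1)^{3k/d}\,M_k .
$$
\end{theorem}

Let $dE$ denote the rotation invariant probability measure on the $d$-dimensional
subspaces of $\R^{n+1}$. We need one average for each side of \eqref{fixedE}.
Both come from pointwise estimates, which do not require $\Sigma$ to be closed.

\begin{lemma}[Mean mass of the source]\label{L:source}
If $\Sigma$ is $k$-convex, then
$$
\int\frac{Z_E}{\omega_d|\Sph^r|}\,dE\le r!\binom nr M_r .
$$
In particular, $Z_E<\infty$ for almost every $E$.
\end{lemma}

\begin{proof}
If $\xi$ is a unit $r$-vector spanning $V$, then
$\det A|_V=\langle(\Lambda^rA)\xi,\xi\rangle$. The eigenvalues of $\Lambda^rA$ are
the products $\kappa_{i_1}\cdots\kappa_{i_r}$. Hence Lemma \ref{L:upper} gives
$JK\le r!\,\sigma_rJ^{1-r}$.

By rotation invariance, the average $c:=\int J^{1-r}\,dE$ is the same for every unit
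vector $\nu$. To compute it, take $\Sigma$ to be the unit sphere, for which
$JK=J^{1-r}$. The fibre over each point of the open unit ball in $E$ is a round
sphere, with total curvature $|\Sph^r|$. Thus $Z_E=\omega_d|\Sph^r|$ for every
$E$, and $c=\omega_d|\Sph^r|/|\Sph^n|$. For general $\Sigma$, Tonelli's theorem gives
$\int Z_E\,dE\le r!\,c\int_\Sigma\sigma_r\,d\mu$, which is the claim.
\end{proof}

\begin{lemma}[Mean determinant of the projected tensor]\label{L:target}
At each point of a $k$-convex hypersurface,
$$
\int b_E\,dE\ge\frac{\sigma_r}{\theta}
\Big[e^2k^2\binom nr\binom{n+1}k\Big]^{-1/d}.
$$
\end{lemma}

\begin{proof}
Choose orthonormal principal directions $e_k,\ldots,e_n$ belonging to the $d$
largest of the eigenvalues $\sigma_{r;i}$, and let $W$ be their span. Let
$\alpha(E,W)$ be the absolute value of the determinant of $P:W\longrightarrow E$.
Since $T\ge\sum_{j\ge k}\sigma_{r;j}\,e_j\otimes e_j$, Proposition \ref{P:lower} gives
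\begin{equation}\label{bE}
b_E^d\ge\alpha(E,W)^2\prod_{j=k}^n\sigma_{r;j}
\ge\alpha(E,W)^2\,\theta^{-d}\binom nr^{-1}\sigma_r^d .
\end{equation}

Now $\alpha(E,W)$ is the absolute inner product of the unit $d$-vectors spanning $E$
and $W$. By Hodge duality it equals the corresponding quantity for the
$k$-dimensional spaces $F$ and $W^\perp$. We may realize $F$ as the column space of an
$(n+1)\times k$ matrix $G$ of independent standard Gaussians. In coordinates for which
$W^\perp=\R^k\times\{0\}$,
$$
\alpha^2=\frac{(\det G_0)^2}{\det G^TG},
$$
where $G_0$ is the upper $k\times k$ block of $G$. The Cauchy--Binet formula gives
${\mathbf E}\det G^TG=k!\binom{n+1}k$. By Gram--Schmidt, $(\det G_0)^2$ is a product
of chi-squared variables $\chi_j^2$ with $j=1,\ldots,k$ degrees of freedom. The
digamma function satisfies $\psi(s)\ge\log s-1/s$, so
${\mathbf E}\log\chi_j^2=\log2+\psi(j/2)\ge\log j-2/j$. Applying Jensen's
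inequality to the denominator,
$$
{\mathbf E}\log\alpha^2\ge-\sum_{j=1}^k\frac2j-\log\binom{n+1}k
\ge-\log\Big[e^2k^2\binom{n+1}k\Big].
$$
Jensen's inequality also gives
${\mathbf E}\,\alpha^{2/d}\ge\exp(\frac1d{\mathbf E}\log\alpha^2)$. Together with
\eqref{bE}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:source}, inequality \eqref{fixedE} holds for almost every $E$.
Integrate it over $E$. Use Lemma \ref{L:target} on the left, and the concavity of
$s\mapsto s^{1/d}$ with Lemma \ref{L:source} on the right. Since
$d\binom nr=k\binom nk$, the normalizing constants in \eqref{Mj} cancel, leaving
\begin{equation}\label{combined}
M_r\le\theta\,Q^{1/d}\,M_r^{1/d}M_k,
\qquad Q:=e^2k^2\,r!\binom nr^2\binom{n+1}k .
\end{equation}
Using $\binom mj\le m^j/j!$, we find
$$
Q\le\frac{e^2k}{(r!)^2}\,(n+1)^{3k-2}\le(n+1)^{3k}.
$$
The last step holds because $e^2k/(r!)^2$ is less than $9$ for $k=1$ and less than $16$
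for $k\ge2$, while $n+1\ge k+2$. If $M_r=0$ there is nothing to prove. Otherwise,
divide \eqref{combined} by $M_r^{1/d}$.
\end{proof}

\begin{corollary}[All pairs of quermassintegrals]\label{C:all}
Fix $0\le l<k\le n-1$. Every closed $k$-convex hypersurface immersed in $\R^{n+1}$
satisfies \eqref{AF} with
$$
C=\prod_{j=l+1}^kL(n,j)^{1/(n-j)} .
$$
For fixed $k$, $C=1+O(n^{-2}\log n)$ as $n\to\infty$. For all $k\le n/2$,
$C\le(n+1)^{8(k-l)/n}$. If $\Sigma$ bounds a domain $\Omega$, then also
$(|\Omega|/\omega_{n+1})^{1/(n+1)}\le C\,M_k^{1/(n-k)}$, with the constant $C$ for $l=0$.
\end{corollary}

\begin{proof}
A $k$-convex hypersurface is $j$-convex for each $j\le k$, so Theorem \ref{T:main}
gives $M_{j-1}^{1/(n-j+1)}\le L(n,j)^{1/(n-j)}M_j^{1/(n-j)}$. Combine these for
$l<j\le k$. For fixed $j$ we have $\log L(n,j)=O(n^{-1}\log n)$. For $j\le n/2$ we
have $L(n,j)\le j(n+1)^3\le(n+1)^4$ and $n-j\ge n/2$. These give the two estimates
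for $C$. The last claim follows from the isoperimetric inequality
$(|\Omega|/\omega_{n+1})^{1/(n+1)}\le M_0^{1/n}$.
\end{proof}

\section{On hypersurfaces with boundary}
\label{S:boundary}

When $\Sigma$ has a boundary, the fibres which meet it need not carry any curvature.
They can be accounted for by the mean volume of the projections of $\p\Sigma$.
With $M_j$ still given by \eqref{Mj}, define
$$
B:=\frac1{\omega_d}\int\Haus^d\big(\pi(\p\Sigma)\big)\,dE,
\qquad
N_k:=M_k+\frac1{\binom nk|\Sph^n|}\int_{\p\Sigma}\sigma_{k-1}\,d\Haus^{n-1}.
$$

\begin{theorem}[Isoperimetry for $k$-convex hypersurfaces]\label{T:boundary}
Fix $2\le k\le n-1$. Every compact $k$-convex hypersurface with smooth boundary
immersed in $\R^{n+1}$ satisfies
\begin{equation}\label{boundary}
M_{k-1}\le L(n,k)\,(M_{k-1}+B)^{1/d}\,N_k .
\end{equation}
\end{theorem}

\begin{proof}
Fix $E$ with $Z_E<\infty$. In the proof of Theorem \ref{T:potential}, replace $g$ by
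$\tilde g:=g+|\Sph^r|1_{\pi(\p\Sigma)}$, whose integral is
$\tilde Z_E:=Z_E+|\Sph^r|\Haus^d(\pi(\p\Sigma))$. The fibre over a regular value in
$\pi(\Sigma)\setminus\pi(\p\Sigma)$ is closed and $r\ge1$, so
$\tilde g\ge|\Sph^r|$ almost everywhere on $\pi(\Sigma)$. If $\tilde Z_E>0$, then
\eqref{BM} provides a convex $1$-Lipschitz function with
$\det D^2u\ge\omega_d|\Sph^r|/\tilde Z_E$ almost everywhere on $\pi(\Sigma)$.

The right side of \eqref{Reilly} now acquires the term
$\int_{\p\Sigma}T\,DU\cdot\eta$, where $\eta$ is the outer conormal. By Lemma
\ref{L:upper}, $0\le T\le k\sigma_rI$. When $|DU|\le1$, this term is therefore at most
$k\int_{\p\Sigma}\sigma_r$. The proof of Corollary \ref{C:fixedE} yields
$$
d\int_\Sigma b_E\,d\mu\le k\Big(\frac{\tilde Z_E}{\omega_d|\Sph^r|}\Big)^{1/d}
\Big(\int_\Sigma\sigma_k\,d\mu+\int_{\p\Sigma}\sigma_r\,d\Haus^{n-1}\Big).
$$
This remains true if $\tilde Z_E=0$, for then $\pi(\Sigma)$ is a null set, so $J$ and
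$b_E$ vanish almost everywhere. By Lemma \ref{L:source}, the average of
$\tilde Z_E/(\omega_d|\Sph^r|)$ is at most $r!\binom nr(M_r+B)$. We conclude by
averaging over $E$ as in the proof of Theorem \ref{T:main}.
\end{proof}

The term $B$ cannot be omitted from \eqref{boundary}, whatever the constant. A cap of
small radius $\epsilon$ on the unit sphere has $M_{k-1}$ of order $\epsilon^n$ and
$N_k$ of order $\epsilon^{n-1}$, whereas $n(d-1)/d<n-1$ for $k\ge2$.

\begin{example}[Scalar-flat hypersurfaces]
Let $n\ge3$, and suppose $\Sigma$ has vanishing scalar curvature $2\sigma_2$ and
non-negative mean curvature $H=\sigma_1$. Take $k=2$, so that $d=n-1$ and
$\omega_dB\le|\p\Sigma|$. Treating the cases $M_1\ge B$ and $M_1<B$ of
\eqref{boundary} separately, we obtain
$$
\int_\Sigma H\le C(n)\bigg[\Big(\int_{\p\Sigma}H\Big)^{\frac{n-1}{n-2}}
+|\p\Sigma|^{\frac1{n-1}}\int_{\p\Sigma}H\bigg].
$$
Thus the total mean curvature of $\Sigma$ is controlled by data on its boundary,
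as is the area of a minimal hypersurface.
\end{example}

\end{document}
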